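# Noetherian Van den Bergh duality and asphericity of Jacobi algebras

Claude

*Autonomous unpublished manuscript*

**Résumé.** Une algèbre de Jacobi indécomposable, de dimension de Gelfand-Kirillov $>1$, est de Calabi-Yau dès qu'elle est finie sur son centre, ou graduée et noethérienne. Ceci résulte d'un théorème de structure pour les dg-algèbres noethériennes à dualité de Van den Bergh.

**Summary.** An indecomposable Jacobi algebra of Gelfand-Kirillov dimension $>1$ is automatically Calabi-Yau if it is finite over its centre, or graded and noetherian. This comes from a structure theorem for noetherian dg algebras with Van den Bergh duality, valid in every dimension. It also shows that every noetherian algebra with Van den Bergh duality is a finite product of prime rings.

**AMS classification:** 16E40, 16E45, 16E65, 16P40, 14A22.

## Introduction.

To a finite quiver $Q$ with a potential $W$, V. Ginzburg attached a dg algebra $\Gamma(Q,W)$. Its homology in degree $0$ is the Jacobi algebra $J=kQ/(\partial_aW)$.

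**Theorem** ([Gi], [Ke, Theorem 6.3 and Appendix]). *The dg algebra $\Gamma(Q,W)$ is Calabi-Yau of dimension $3$.*

Call a dg algebra *aspherical* if its homology is concentrated in degree $0$. When $\Gamma(Q,W)$ is aspherical, $J$ is itself Calabi-Yau. It then has a fundamental class, a duality given by the cap product, and a Batalin-Vilkovisky structure on its Hochschild cohomology ([VdB1], [Gi], [La]). Conversely, graded or complete Calabi-Yau algebras of dimension $3$ come from potentials ([Bo], [VdB2]), although ungraded ones need not ([D2]).

Asphericity fails for many potentials, and it is usually established one family at a time. For dimer models this is done in [Br], [D1] and [M-R]; the parallel problem in dimension $2$ is studied in [K-S] and [Le]. We prove that under the usual finiteness conditions, only small dimension can prevent it.

**Theorem 6.1.** *Let $J$ be the Jacobi algebra of a finite quiver with potential, over any field $k$. Assume one of the following:*

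*a) $J$ is a finite module over its centre;*

*b) $J$ is noetherian, and $W$ is homogeneous for some positive degrees of the arrows;*

*c) $J$ is prime, and its centre is not algebraic over $k$.*

*Then $J=J_1\times\dots\times J_r\times J'$, where the $J_i$ are prime Calabi-Yau algebras of dimension $3$ and $\operatorname{GKdim}J'\le1$. If $J$ is indecomposable and $\operatorname{GKdim}J>1$, then $\Gamma(Q,W)$ is aspherical and $J$ is Calabi-Yau.*

The closest earlier result known to us concerns nondegenerate dimer algebras on a torus. These are cancellative when noetherian ([Be]), and hence Calabi-Yau ([D1]).

In a) and b) we assume nothing about depth, nilpotent ideals or the dimensions of the components of $J$. These are controlled by a theorem valid in all dimensions. The terms are defined in 1.1.

**Theorem 4.1.** *Let $\Gamma$ be a noetherian dg algebra with duality of dimension $d$, and let $\Lambda=H_0(\Gamma)$. There is a central idempotent $z$ of $\Lambda$ such that:*

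*a) $zH_i(\Gamma)=H_i(\Gamma)z=0$ for $i>0$;*

*b) $\Lambda z$ is a finite product of prime algebras with duality of dimension $d$, which are Calabi-Yau if $\Gamma$ is;*

*c) $\operatorname{Ext}^i_\Gamma(\Lambda(1-z),\Gamma)=0$ for $i\le1$.*

Condition c) says that the remaining factor has codimension at least $2$ (see 4.2). For ordinary algebras we obtain an analogue of the fact that a regular commutative ring is a product of normal domains.

**Theorem 3.1.** *A noetherian algebra with Van den Bergh duality is a finite product of prime algebras with duality, whose centres are integrally closed. If the algebra is Calabi-Yau, these factors are maximal orders.*

Conclusions of this kind were known for rings integral over their centre ([B-H]), for PI rings ([S-Z]), and under Auslander and Cohen-Macaulay conditions ([St]). Theorem 3.1 needs no grading, polynomial identity or growth condition.

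The proofs rest on two facts.

1) If $\Gamma$ is noetherian and Calabi-Yau, then for every quotient ring $R$ of $\Lambda$ the natural map
$$\operatorname{Ext}^*_\Gamma(R,\Gamma)\longrightarrow\operatorname{Ext}^*_\Gamma(R,R)\tag{S}$$
is injective. When $R$ is the residue field of a commutative local ring, the nonvanishing of this map is a known test for regularity (see [A-V]).

2) Over a noetherian graded algebra, the first local cohomology of a noetherian bimodule has bounded dimension in very negative degrees.

T. Lambre [La] compares Calabi-Yau algebras with orientable Poincaré duality groups. Our results extend his dictionary to spaces not known in advance to be aspherical.

| Closed oriented $3$-manifold $X$ | Quiver with potential |
|---|---|
| chains on $\Omega X$ | $\Gamma(Q,W)$ |
| $k[\pi]$, where $\pi=\pi_1X$ | $J$ |
| chains on the universal cover | $J\otimes^L_\Gamma J$ |
| $\pi_2X=H^1(\pi,\mathbb Z[\pi])$ | $H_1(\Gamma)=H^1(J,J^e)$ |
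| $\pi$ virtually cyclic | $\operatorname{GKdim}J\le1$ |
| $X$ is aspherical if $\pi$ is polycyclic and not virtually cyclic | Theorem 6.1 |

The sections are the following.

1. Reminders on dg algebras with duality.
2. A splitting theorem.
3. Noetherian algebras with duality.
4. Asphericity.
5. Local cohomology in negative degrees.
6. Jacobi algebras.

## 1. Reminders on dg algebras with duality.

We work over a field $k$, with $\otimes=\otimes_k$ and $V^*=\operatorname{Hom}_k(V,k)$. "Noetherian" means left and right noetherian. Our dg algebras $\Gamma$ are graded homologically and vanish in negative degrees. We write $H^i=H_{-i}$ and $\Lambda=H_0(\Gamma)$. A $\Lambda$-module is regarded as a $\Gamma$-module in degree $0$. Tensor products over $\Gamma$ are derived.

**Definition 1.1.** *The dg algebra $\Gamma$ has duality of dimension $d$ if it is perfect over $\Gamma^e$ and*
$$\operatorname{RHom}_{\Gamma^e}(\Gamma,\Gamma^e)\cong\mathcal D[-d],$$
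*where $\mathcal D$ is an invertible bimodule such that $\mathcal D$ and $\mathcal D^{-1}$ have no negative homology. It is Calabi-Yau if $\mathcal D\cong\Gamma$. It is noetherian if $\Lambda$ is noetherian and each $H_i(\Gamma)$ is a finitely generated $\Lambda$-module on each side.*

For an ordinary algebra this is Van den Bergh duality in the sense of [La, 4.1]. In Sections 1 to 4, $\Gamma$ has duality of dimension $d$.

Tensoring with $\mathcal D$ on either side is t-exact, since this functor and its inverse both preserve the absence of negative homology. Thus $M\mapsto\mathcal D^{-1}\otimes_\Gamma M\otimes_\Gamma\mathcal D$ is a t-exact monoidal autoequivalence on bimodules. For an ideal $I$ of $\Lambda$, it carries $\Gamma\to\Lambda/I$ to $\Gamma\to\Lambda/\nu I$, where
$$\nu I=\mathcal D_0^{-1}I\,\mathcal D_0,\qquad \mathcal D_0=H_0(\mathcal D).$$
The bijection $\nu$ preserves inclusions and products of ideals. It is the identity in the Calabi-Yau case.

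Since $\Gamma$ is perfect over $\Gamma^e$, for a left module $X$ and a right module $Y$ we have, naturally,
$$\operatorname{RHom}_{\Gamma^e}(\Gamma,X\otimes Y)\cong Y\otimes_\Gamma\mathcal D\otimes_\Gamma X[-d].\tag1$$
For a finite-dimensional left $\Lambda$-module $V$, taking $Y=V^*$ gives
$$\operatorname{RHom}_\Gamma(V,X)\cong V^*\otimes_\Gamma\mathcal D\otimes_\Gamma X[-d].\tag2$$

Put $K=\Lambda\otimes_\Gamma\Lambda$. The following facts are standard; for Jacobi algebras, compare b) with [Gi, §5.3].

**Proposition 1.2.**

*a) $K$ is represented by a complex of finitely generated projective $\Lambda^e$-modules in degrees $0,\dots,d$, with $H_0K=\Lambda$ and $H_1K=0$. For $i\le1$, the functors $\operatorname{Ext}^i_\Gamma$ and $\operatorname{Ext}^i_\Lambda$ agree on $\Lambda$-modules.*

*b) $\Gamma$ is aspherical if and only if $H_iK=0$ for all $i>0$.*

*c) If $\Gamma$ is Calabi-Yau, then $H_{d-i}K\cong H^i(\Lambda,\Lambda^e)$ for $i=0,1$.*

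*d) If $\Lambda$ is noetherian and the $H_iK$ are finitely generated on each side, then $\Gamma$ is noetherian.*

*e) If $\Gamma$ is noetherian, every finitely generated left or right $\Lambda$-module is perfect over $\Gamma$.*

Proof. The complex $K=\Gamma\otimes_{\Gamma^e}\Lambda^e$ is perfect over $\Lambda^e$ and has no negative homology. By (1), its dual is $\Lambda\otimes_\Gamma\mathcal D\otimes_\Gamma\Lambda[-d]$, which has no cohomology above degree $d$. This gives the range of degrees in a).

If a bounded below module $N$ has its lowest homology in degree $r$, so does $\Lambda\otimes_\Gamma N$, and both equal $H_rN$. Apply this to the triangle
$$\Lambda\otimes_\Gamma\tau_{\ge1}\Gamma\to\Lambda\to K.$$
We get $H_0K=\Lambda$ and $H_1K=0$. We also get $H_{r+1}K=H_r(\Gamma)$ for the least $r\geq1$ with $H_r(\Gamma)\ne0$, which proves b).

On either side we now have $K\cong\Lambda\oplus\tau_{\ge2}K$. The last assertion of a) follows, since $\operatorname{RHom}_\Gamma(M,X)=\operatorname{RHom}_\Lambda(K\otimes^L_\Lambda M,X)$.

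For c), the dual of $K$ is $K[-d]$. By a), it computes $H^i(\Lambda,\Lambda^e)$ for $i\le1$.

Under the hypothesis of d), $\Lambda\otimes_\Gamma M=K\otimes^L_\Lambda M$ has finitely generated homology groups for every finitely generated left $\Lambda$-module $M$. Suppose that $\Lambda\otimes_\Gamma\tau_{\ge r}\Gamma$ has finitely generated homology groups, as it does for $r=0$. Then its homology in degree $r$, namely $H_r(\Gamma)$, is finitely generated. The triangle $\tau_{\ge r+1}\Gamma\to\tau_{\ge r}\Gamma\to H_r(\Gamma)[r]$ continues the induction. The right side is symmetric.

In e), a finitely generated module $M$ has a semifree resolution with finitely many generators in each degree. By a), $Y\otimes_\Gamma M$ lies in degrees $0,\dots,d$ for every right $\Lambda$-module $Y$. A module with these two properties is perfect ([Lu, §7.2.4]). ∎

## 2. A splitting theorem.

The next lemma is the familiar symmetry of a rigid dualizing complex; compare [Y-Z].

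**Lemma 2.1.** *Let $M$ be a $\Gamma$-bimodule which is perfect on each side. There is an isomorphism in $D(\Gamma^e)$*
$$\mathcal D\otimes_\Gamma\operatorname{RHom}_\Gamma(M,\Gamma)\cong\operatorname{RHom}_{\Gamma^{op}}(M,\Gamma)\otimes_\Gamma\mathcal D.$$

Proof. Write $M^l$ and $M^r$ for the two duals. Adjunction, left perfectness and (1) give
$$\operatorname{RHom}_{\Gamma^e}(M,\Gamma\otimes\Gamma)
\cong\operatorname{RHom}_{\Gamma^e}(\Gamma,M^l\otimes\Gamma)
\cong\mathcal D\otimes_\Gamma M^l[-d].$$
Using right perfectness instead, the same object is
$$\operatorname{RHom}_{\Gamma^e}(\Gamma,\Gamma\otimes M^r)\cong M^r\otimes_\Gamma\mathcal D[-d].$$
All these maps respect the inner bimodule structure of $\Gamma\otimes\Gamma$. ∎

**Theorem 2.2.** *Suppose that $\Gamma$ is noetherian, and let $I$ be an ideal of $\Lambda$. For every $i$, the map*
$$\operatorname{Ext}^i_\Gamma(\Lambda/I,\Gamma)\longrightarrow\operatorname{Ext}^i_\Gamma(\Lambda/I,\Lambda/\nu I)$$
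*induced by $\Gamma\to\Lambda/\nu I$ is injective. Its source is a finitely generated $\Lambda$-module on each side.*

Proof. Put $R=\Lambda/I$ and $\omega_R=\operatorname{RHom}_\Gamma(R,\Gamma)$. By 1.2 e), $R$ is perfect on each side. So 2.1 gives
$$\omega_R\cong N\otimes_\Gamma\mathcal D,\qquad N=\mathcal D^{-1}\otimes_\Gamma\operatorname{RHom}_{\Gamma^{op}}(R,\Gamma).$$
The complex $\omega_R$ is perfect on the right by definition, and on the left by this formula. This proves the finiteness assertion.

The right action of $\Gamma$ on $N$ comes from its left action on $R$. Hence $N$ is the restriction of a complex of right $R$-modules. The natural map $N\to N\otimes_\Gamma R$ therefore has a retraction in $D(\Gamma^{op})$, namely
$$N\otimes_\Gamma R\to N\otimes^L_RR=N.$$

As $R$ is perfect, the map in the statement is the cohomology of $\omega_R\to\omega_R\otimes_\Gamma\Lambda/\nu I$. By the definition of $\nu$, this is identified with
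$$N\otimes_\Gamma\mathcal D\longrightarrow N\otimes_\Gamma R\otimes_\Gamma\mathcal D.$$
It is thus a split monomorphism. ∎

## 3. Noetherian algebras with duality.

Recall that a prime noetherian ring $A$ is a *maximal order* if an element $x$ of its quotient ring lies in $A$ whenever $Ix\subset I$ or $xI\subset I$ for some nonzero ideal $I$.

**Theorem 3.1.** *A noetherian algebra $A$ with Van den Bergh duality is a finite product of prime algebras with duality, whose centres are integrally closed. If $A$ is Calabi-Yau, these factors are maximal orders.*

Proof. Let $r(I)=\operatorname{Hom}_A(A/I,A)$ be the right annihilator of an ideal $I$. In degree $0$, Theorem 2.2 says
$$r(I)\cap\nu I=0.\tag3$$
In degree $1$, recall that $\operatorname{Ext}^1_A(A/I,X)$ is the cokernel of $X\to\operatorname{Hom}_A(I,X)$. A map $I\to A$ with image in $I$ becomes zero in $\operatorname{Hom}_A(I,A/I)$. So Theorem 2.2 gives:

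(4) *If $\nu I=I$, every endomorphism of the left module $I$ is right multiplication by an element of $A$.*

The largest nilpotent ideal $N$ is stable under $\nu$. If $N$ were nonzero, its last nonzero power would lie in $r(N)\cap N$, contradicting (3). Thus $A$ is semiprime.

Let $P$ be a minimal prime. Let $P'$ be the intersection of the other minimal primes, with $P'=A$ if there are none. Then $P\cap P'=0$, $r(P)=P'$ and $P'\not\subset P$. By (3) we have $P'\cdot\nu P=0$, so $\nu P\subset P$. Since $\nu$ permutes the minimal primes, $\nu P=P$ and $\nu P'=P'$.

Apply (4) to the projection of $P\oplus P'$ onto $P'$. We obtain $x\in A$ with $Px=0$ and $P'(1-x)=0$. Hence $x\in P'$ and $1-x\in P$, so $A=P\oplus P'$. It follows that $A$ is the product of the rings $A/P$. Each of them inherits the duality, because $\nu P=P$.

Now let $A$ be prime. If it is Calabi-Yau, (4) holds for all ideals, and also for $A^{op}$. So $A$ is a maximal order.

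In general, let $x$ be an element of the fraction field of the centre $Z$ which is integral over $Z$. Choose $c\neq0$ in $Z$ with $cx^n\in Z$ for all $n\geq0$, and put $I=\sum_n cx^nA$. Central elements act in the same way on both sides of $\mathcal D=H^d(A,A^e)$, so $\nu I=I$. Since $Ix\subset I$, (4) gives $x\in A$. ∎

**Corollary 3.2.** *A noetherian Artin-Schelter Gorenstein Hopf algebra of finite global dimension, with bijective antipode, is a finite product of prime rings.*

Proof. Such a Hopf algebra has Van den Bergh duality ([B-Z]). ∎

The Gorenstein condition is conjectured to hold for all noetherian Hopf algebras; see the survey [Go].

## 4. Asphericity.

**Theorem 4.1.** *Suppose that $\Gamma$ is noetherian. There is a central idempotent $z$ of $\Lambda$ such that:*

*a) $zH_i(\Gamma)=H_i(\Gamma)z=0$ for $i>0$;*

*b) $\Lambda z$ is a finite product of prime algebras with duality of dimension $d$, which are Calabi-Yau if $\Gamma$ is;*

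*c) $\operatorname{Ext}^i_\Gamma(\Lambda(1-z),\Gamma)=0$ for $i\le1$.*

Proof. Put $\omega=\operatorname{RHom}_\Gamma(\Lambda,\Gamma)$. For a left $\Lambda$-module $B$, adjunction gives
$$\operatorname{RHom}_\Gamma(B,\Gamma)=\operatorname{RHom}_\Lambda(B,\omega).\tag5$$

*First step: the cohomology of $\omega$.* By 2.2 with $I=0$, the group $H^i\omega$ embeds in $\operatorname{Ext}^i_\Gamma(\Lambda,\Lambda)$. By 1.2 a), the latter vanishes for $i<0$, for $i=1$ and for $i>d$, and it equals $\Lambda$ for $i=0$. Hence $H^i\omega=0$ for those three ranges of $i$, and $H=H^0\omega$ is an ideal of $\Lambda$.

Conjugation by $\mathcal D$ preserves the map $\Gamma\to\Lambda$ and commutes with taking duals. Therefore $\nu H=H$.

*Second step: $H$ is a direct factor.* Put $B=\Lambda/H$. The cone of $H\to\omega$ has cohomology in degrees $\ge2$ only. By (5), the $\Gamma$-linear map $H\to\omega\to\Gamma$ thus induces isomorphisms
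$$\operatorname{Ext}^i_\Lambda(B,H)\cong\operatorname{Ext}^i_\Gamma(B,\Gamma),\qquad i=0,1.$$
The composite $H\to\Gamma\to B$ is zero, since it is a map between modules in degree $0$ which vanishes on $H_0$. On the other hand, 2.2 says that $\operatorname{Ext}^i_\Gamma(B,\Gamma)\to\operatorname{Ext}^i_\Gamma(B,B)$ is injective. Consequently
$$\operatorname{Hom}_\Lambda(B,H)=0=\operatorname{Ext}^1_\Lambda(B,H).$$

The second equality gives $H=\Lambda z$ and $B\cong\Lambda(1-z)$ for an idempotent $z$. The first gives $(1-z)\Lambda z=0$. As $H$ is an ideal, $z\Lambda(1-z)=0$ too. So $z$ is central, and c) follows from the first step.

*Third step: the higher homology.* The class $z\in H^0\omega$ is a morphism $s:\Lambda\to\Gamma$ of left modules. The composite $\Gamma\to\Lambda\xrightarrow{s}\Gamma$ is right multiplication by $z$. It factors through $\Lambda$, so $H_i(\Gamma)z=0$ for $i>0$.

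The same argument for right modules gives a central idempotent $z'$ with $z'H_i(\Gamma)=0$ for $i>0$. By 2.1 and $\nu H=H$, the bimodules $\Lambda z$ and $\Lambda z'$ are isomorphic. Thus $z=z'$, which proves a).

*Fourth step: duality for $A=\Lambda z$.* By the third step, $A$ is the direct summand $\Gamma z$ of $\Gamma$. Hence $\Gamma\otimes_{\Gamma^e}A^e=A\otimes_\Gamma A=A$, and $A$ is perfect over $A^e$. By (1),
$$\operatorname{RHom}_{A^e}(A,A^e)\cong A\otimes_\Gamma\mathcal D\otimes_\Gamma A[-d]\cong z\mathcal D_0z[-d].$$
The equality $\nu H=H$ means that $z\mathcal D_0=\mathcal D_0z$. So this bimodule is invertible over $A$, and it is $A$ in the Calabi-Yau case. Theorem 3.1 now gives b). ∎

**Corollary 4.2.** *Suppose moreover that $\Lambda$ is a finitely generated algebra, finite over its centre. Then each prime factor of $\Lambda z$ has Gelfand-Kirillov dimension $d$, and $\Lambda(1-z)$ is zero or has dimension at most $d-2$.*

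*In particular, if $\Lambda$ is indecomposable of dimension at least $d-1$, then $\Gamma$ is aspherical.*

Proof. Suppose that $\Lambda'=\Lambda(1-z)$ is nonzero, of dimension $n$. By the Artin-Tate lemma and Noether normalization, it is finite over a central polynomial ring $S$ in $n$ variables.

The complex $\omega'=\operatorname{RHom}_\Gamma(\Lambda',\Gamma)$ has finitely many cohomology modules, all in degrees $\ge2$. They are finitely generated on the left, by 2.2. By generic freeness, they and $\Lambda'$ are free over $S_{\mathfrak n}$ after localization at a suitable maximal ideal $\mathfrak n$.

Put $V=\Lambda'/\mathfrak n\Lambda'$, a nonzero finite-dimensional module. A regular system of parameters of $S_{\mathfrak n}$ kills $V$ and is a regular sequence on those free modules. By Rees's lemma, $\operatorname{Ext}^i_{\Lambda'}(V,H^j\omega')=0$ for $i<n$. So by (5), $\operatorname{Ext}^i_\Gamma(V,\Gamma)=0$ for $i<n+2$. By (2), this group is nonzero exactly for $i=d$. Thus $n\le d-2$.

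For a prime factor $A$ of $\Lambda z$, of dimension $n$, repeat the argument with $A$ in place of both $\Lambda'$ and $\omega'$. The first nonzero group is $\operatorname{Ext}^n_A(V,A)\cong\operatorname{Hom}_A(V,V)$, so $n=d$. ∎

## 5. Local cohomology in negative degrees.

In this section $\Lambda=\bigoplus_{j\ge0}\Lambda_j$ is a noetherian graded algebra with finite-dimensional components. For a graded left module $M$, put
$$H^i_{\mathfrak m}(M)=\varinjlim_n\operatorname{Ext}^i_\Lambda(\Lambda/\Lambda_{\ge n},M),\qquad
\widetilde M=\varinjlim_n\operatorname{Hom}_\Lambda(\Lambda_{\ge n},M).$$
There is an exact sequence $0\to H^0_{\mathfrak m}(M)\to M\to\widetilde M\to H^1_{\mathfrak m}(M)\to0$.

**Proposition 5.1.** *Let $M$ be a graded bimodule, finitely generated on each side. There are integers $b$ and $j_0$ such that $\dim H^1_{\mathfrak m}(M)_j\le b$ for all $j\le j_0$.*

Proof. Call a finitely generated graded left module $M$ *good* if $\dim\widetilde M_j$ is bounded for $j\ll0$. For such $j$ we have $\widetilde M_j=H^1_{\mathfrak m}(M)_j$. The functor $M\mapsto\widetilde M$ is left exact, so goodness passes to shifts, submodules and extensions.

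*First step: reduction to a prime ring.* Choose a nonzero graded sub-bimodule of $M$ whose left annihilator $P$ is maximal. Then $P$ is prime. The sub-bimodule is torsion-free over $R=\Lambda/P$, because it is finitely generated on the right. So it embeds in a finite sum of shifts of $R$. These are standard facts on noetherian bimodules and prime Goldie rings ([G-W], and [G-S] for the graded theory).

By noetherian induction it suffices to show that $R$ is good. If $R$ is finite-dimensional, then $\widetilde R=0$. Otherwise $R$, being prime, has no nonzero finite-dimensional left ideal.

*Second step: reduction to a uniform module.* Let $L$ be a graded uniform left ideal of $R$. The nonzero ideal $LR$ is finitely generated on each side. So we can write
$$LR=\sum_h l_hR=\sum_{i=1}^tLr_i,$$
with finitely many homogeneous $l_h\in L$ and $r_i\in R$. The map $r\mapsto(rl_h)_h$ embeds $R$ in a finite sum of shifts of $L$. It remains to show that $L$ is good.

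The module $\widetilde L$ is an essential extension of $L$, so it has no nonzero finite-dimensional submodule. For $x\in\widetilde L$ and $n$ large, $Px$ is a quotient of the finite-dimensional space $P/P\Lambda_{\ge n}$, and hence is zero. So $\widetilde L$ is an $R$-module, and it is torsion-free.

*Third step: counting dimensions.* Let $s_i=\deg r_i$, and let $0\ne x\in\widetilde L_j$. Since $LRx\ne0$, at least one of the maps
$$L\to\widetilde L,\qquad l\mapsto lr_ix$$
is nonzero. Such a map is injective, because $L$ is uniform and $\widetilde L$ is torsion-free. For large $u$ it sends $L_u$ into $L_{u+s_i+j}$.

Suppose first that the numbers $\dim L_u$ are unbounded. If $j<-\max s_i$, we would have $\dim L_u\le\dim L_{u-m}$ for some fixed $m>0$ and all large $u$. This is impossible. So $\widetilde L_j=0$ for these $j$.

Suppose now that $\dim L_u\le c$ for all $u$. Let $U\subset\widetilde L_j$ be a finite-dimensional subspace. Choose a nonzero $l\in L_u$, with $u$ so large that $lr_iU\subset L$ for all $i$. By the injectivity just proved, $x\mapsto(lr_ix)_i$ is injective on $U$. Hence $\dim U\le tc$.

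In both cases $L$ is good. ∎

## 6. Jacobi algebras.

Let $\Gamma=\Gamma(Q,W)$, so that $\Lambda=J$, $d=3$ and $\mathcal D=\Gamma$. By 1.2, the homology of $K=J\otimes_\Gamma J$ is
$$H_0K=J,\qquad H_1K=0,\qquad H_2K=H^1(J,J^e),\qquad H_3K=H^0(J,J^e).\tag6$$

**Theorem 6.1.** *Assume one of the following:*

*a) $J$ is a finite module over its centre;*

*b) $J$ is noetherian, and $W$ is homogeneous for some positive degrees of the arrows;*

*c) $J$ is prime, and its centre is not algebraic over $k$.*

*Then $J=J_1\times\dots\times J_r\times J'$, where the $J_i$ are prime Calabi-Yau algebras of dimension $3$ and $\operatorname{GKdim}J'\le1$. If $J$ is indecomposable and $\operatorname{GKdim}J>1$, then $\Gamma$ is aspherical and $J$ is Calabi-Yau.*

Proof in case a). The centre $Z$ is a finitely generated algebra, and $J^e$ is finite over $Z\otimes Z$. So each $H^i(J,J^e)$ is finite over $Z\otimes Z$. It is killed by the elements $c\otimes1-1\otimes c$ with $c\in Z$, so it is finite over $Z$ on each side. By (6) and 1.2 d), $\Gamma$ is noetherian. Now apply 4.1 and 4.2. If $J$ is indecomposable of dimension $>1$, then $z=1$, so $\Gamma$ is aspherical.

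Proof in case b). The grading extends to an internal grading of $\Gamma$, for which the Calabi-Yau isomorphism is homogeneous. We suppress the resulting shift. Let $S_v$ be the graded simple left module at the vertex $v$, and let $J^*$ be the graded dual of $J$.

*First step: a minimal model of $K$.* As a complex of graded projective left modules, bounded below in internal degree, $K$ is homotopy equivalent to a minimal complex $F$. By 1.2 a), $F_0=J$ and $F_1=0$. By (2), the number of shifts of $Je_v$ in $F_i$ is
$$\dim H_i(S_v^*\otimes_JK)=\dim\operatorname{Ext}^{3-i}_\Gamma(S_v,J).$$
Since $J$ is noetherian, $\operatorname{Hom}_J(S_v,J)$ is finite-dimensional, so $F_3$ is finitely generated. The multiplicity in $F_2$ is $m_v=\dim\operatorname{Ext}^1_J(S_v,J)$. We claim that it is finite.

*Second step: the case where $e_vJ$ is finite-dimensional.* The sum of the finite-dimensional right ideals is a finite-dimensional two-sided ideal containing $e_v$. So $Je_v$ is finite-dimensional. The group $\operatorname{Ext}^1_J(S_v,J)$ is a quotient of $\operatorname{Hom}_J(J_{>0}e_v,J)$. All maps in the latter space land in the largest finite-dimensional left ideal of $J$. Hence $m_v<\infty$.

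*Third step: the case where $e_vJ$ is infinite-dimensional.* Apply (2) to $V=J/J_{\ge n}$ and pass to the limit. We obtain
$$H^1_{\mathfrak m}(J)\cong H_2(J^*\otimes_JK)=\operatorname{coker}\,(J^*\otimes_JF_3\to J^*\otimes_JF_2).$$
Each summand $Je_v$ of $F_2$ contributes a shift of $(e_vJ)^*$.

Let $g$ be the largest degree of an arrow. By taking subpaths of long nonzero paths, we see that any $g$ consecutive nonnegative integers include a degree in which $e_vJ\neq0$. The degrees of the generators of $F_2$ are bounded below. So if $m_v=\infty$, the space $J^*\otimes_JF_2$ has infinite-dimensional components in arbitrarily negative degrees. The components of $J^*\otimes_JF_3$ are finite-dimensional. Thus $H^1_{\mathfrak m}(J)$ would contradict 5.1, and the claim is proved.

The homology of $K$ is therefore finitely generated on the left, and by symmetry on the right. By 1.2 d), $\Gamma$ is noetherian, and 4.1 provides an idempotent $z$. Like every central idempotent of $J$, it has degree $0$.

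*Fourth step: the growth of $J'=J(1-z)$.* By 4.1 c), the complex $\operatorname{RHom}_\Gamma(J',\Gamma)$ has cohomology only in degrees $2$ and $3$. Call these two bimodules $M$ and $N$. They are finitely generated on each side, by 2.2. For a finite-dimensional $J'$-module $V$, formulas (5) and (2) give an exact sequence
$$0\to\operatorname{Ext}^1_{J'}(V,M)\to V^*\to\operatorname{Hom}_{J'}(V,N).$$
Taking $V=J'/J'_{\ge n}$ and passing to the limit gives
$$0\to H^1_{\mathfrak m}(M)\to(J')^*\to H^0_{\mathfrak m}(N).$$
The last term is finite-dimensional. By 5.1, the numbers $\dim J'_j$ are bounded, so $\operatorname{GKdim}J'\le1$. We conclude as in case a).

Proof in case c). Let $t$ be a central element which is transcendental over $k$. As $J$ is prime, it is torsion-free, hence flat, over $k[t]$. The central element $t\otimes1-1\otimes t$ of $J^e$ therefore acts injectively on $J\otimes J$, with cokernel $J\otimes_{k[t]}J$. It kills $J$, so
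$$H^0(J,J^e)=0,\qquad H^1(J,J^e)\cong H^0(J,J\otimes_{k[t]}J).$$
If the second group vanishes, then $\Gamma$ is aspherical by (6) and 1.2 b).

Otherwise put $E=k(t)\otimes_{k[t]}J$, a prime algebra. There is then a nonzero tensor $\sum a_i\otimes b_i\in E\otimes_{k(t)}E$ with
$$\sum xa_i\otimes b_i=\sum a_i\otimes b_ix\quad\text{for all }x\in E.$$
If the $b_i$ are chosen linearly independent, the $a_i$ span a nonzero left ideal of finite dimension over $k(t)$. This left ideal is faithful because $E$ is prime. So $J$ embeds in a matrix algebra over $k(t)$, and $\operatorname{GKdim}J\le1$. ∎

In cases a) and b) the $J_i$ are maximal orders, by 3.1. In case a) they have dimension $3$, by 4.2. In particular, no Jacobi algebra finite over its centre has Gelfand-Kirillov dimension $2$.

**Corollary 6.2.** *Let $J$ be as in 6.1, indecomposable and of Gelfand-Kirillov dimension $>1$. For every bimodule $M$, the cap product with a fundamental class is an isomorphism $H^p(J,M)\cong H_{3-p}(J,M)$. Moreover $H^*(J,J)$ is a Batalin-Vilkovisky algebra.*

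Proof. These statements hold for every Calabi-Yau algebra of dimension $3$ ([La, 4.2 and 5.2], [Gi]). ∎

**Corollary 6.3.** *Let $A=\mathbb CQ/I$, where $I$ is homogeneous for path length and generated in degrees $\ge2$. Suppose that $A$ is noetherian, indecomposable and of Gelfand-Kirillov dimension $>1$. Then $A$ is Calabi-Yau of dimension $3$ if and only if it is the Jacobi algebra of a homogeneous potential.*

Proof. Necessity is Bocklandt's theorem [Bo, Theorem 3.1]. Sufficiency is 6.1 b). ∎

**Remarks.**

- The factor $J'$ does occur. One loop with $W=0$ gives $J=k[x]$, and $\Gamma$ is not aspherical.

- In 6.1 b), noetherianity on one side is not enough. Take $W=xyz-xzy$ on three loops, and join a second vertex to the first by one arrow. Then $J=\left(\begin{smallmatrix}S&S\\0&k\end{smallmatrix}\right)$ with $S=k[x,y,z]$. This algebra is graded, indecomposable, left noetherian and of Gelfand-Kirillov dimension $3$. It has a one-dimensional right ideal, which (2) forbids in a Calabi-Yau algebra of positive dimension.

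- In 6.1 c), primeness alone is not enough. The potential $zxy-z$ gives $J=k\langle x,y\rangle/(xy-1)$, which is prime of Gelfand-Kirillov dimension $2$. It is hereditary and has a one-dimensional module, so by (2) it is not Calabi-Yau of dimension $3$.

- For $d\ge4$, the finiteness of the $H_i(\Gamma)$ cannot be dropped from 4.2. The chain algebra of the loop space of $T^4\#(S^2\times S^2)$ is Calabi-Yau of dimension $4$, with $H_0=k[\mathbb Z^4]$, and it is not aspherical.

- We do not know whether 6.1 holds for every noetherian Jacobi algebra, and we have not treated completed Jacobi algebras. For noetherian $J$, Theorem 4.1 applies as soon as $H^0(J,J^e)$ and $H^1(J,J^e)$ are finitely generated on each side.

## Bibliography.

[A-V] L. Avramov & O. Veliche, Stable cohomology over local rings, *Adv. Math.*, **213**, 2007, 93-139.

[Be] C. Beil, Noetherian criteria for dimer algebras, *J. Algebra*, **585**, 2021, 294-315.

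[Bo] R. Bocklandt, Graded Calabi Yau algebras of dimension 3, *J. Pure Appl. Algebra*, **212**, 2008, 14-32.

[Br] N. Broomhead, *Dimer models and Calabi-Yau algebras*, Mem. Amer. Math. Soc., **215**, 2012.

[B-H] K. Brown & C. Hajarnavis, Homologically homogeneous rings, *Trans. Amer. Math. Soc.*, **281**, 1984, 197-208.

[B-Z] K. Brown & J. Zhang, Dualising complexes and twisted Hochschild (co)homology for noetherian Hopf algebras, *J. Algebra*, **320**, 2008, 1814-1850.

[D1] B. Davison, Consistency conditions for brane tilings, *J. Algebra*, **338**, 2011, 1-23.

[D2] B. Davison, Superpotential algebras and manifolds, *Adv. Math.*, **231**, 2012, 879-912.

[Gi] V. Ginzburg, Calabi-Yau algebras, arXiv:math/0612139.

[Go] K. Goodearl, Noetherian Hopf algebras, *Glasgow Math. J.*, **55A**, 2013, 75-87.

[G-S] K. Goodearl & J. T. Stafford, The graded version of Goldie's theorem, *Contemp. Math.*, **259**, 2000, 237-240.

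[G-W] K. Goodearl & R. Warfield, *An introduction to noncommutative noetherian rings*, 2nd ed., Cambridge University Press, 2004.

[K-S] D. Kaplan & T. Schedler, Multiplicative preprojective algebras are 2-Calabi-Yau, arXiv:1905.12025.

[Ke] B. Keller, Deformed Calabi-Yau completions, with an appendix by M. Van den Bergh, *J. Reine Angew. Math.*, **654**, 2011, 125-180.

[La] T. Lambre, Dualité de Van den Bergh et structure de Batalin-Vilkoviskiĭ sur les algèbres de Calabi-Yau, *J. Noncommut. Geom.*, **4**, 2010, 441-457. Numbering as in the arXiv version.

[Le] Y. Lekili, Kodaira fibres and wrapped Floer cohomology, arXiv:2609.23884.

[Lu] J. Lurie, *Higher Algebra*, 2017.

[M-R] S. Mozgovoy & M. Reineke, On the noncommutative Donaldson-Thomas invariants arising from brane tilings, *Adv. Math.*, **223**, 2010, 1521-1544.

[St] J. T. Stafford, Auslander-regular algebras and maximal orders, *J. London Math. Soc.*, **50**, 1994, 276-292.

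[S-Z] J. T. Stafford & J. Zhang, Homological properties of (graded) noetherian PI rings, *J. Algebra*, **168**, 1994, 988-1026.

[VdB1] M. Van den Bergh, A relation between Hochschild homology and cohomology for Gorenstein rings, *Proc. Amer. Math. Soc.*, **126**, 1998, 1345-1348; erratum, **130**, 2002, 2809-2810.

[VdB2] M. Van den Bergh, Calabi-Yau algebras and superpotentials, *Selecta Math.*, **21**, 2015, 555-603.

[Y-Z] A. Yekutieli & J. Zhang, Rings with Auslander dualizing complexes, *J. Algebra*, **213**, 1999, 1-51.
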